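\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wK}{\widetilde{K}}
\DeclareMathOperator{\ad}{ad}
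\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Homogeneity of polar foliations on simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\F$ be an irreducible polar foliation of codimension at least three on a compact simply connected manifold $M$. We prove that, if the sections have constant positive curvature, then $\F$ is obtained from the isotropy representation of a symmetric space by an associated bundle construction. If the sections are flat and any two points are joined by a broken horizontal geodesic, the same holds with a Hermann action in place of the isotropy representation, and $M$ is diffeomorphic to a biquotient. Nothing is assumed about the isometries of $M$, or about its curvature away from the sections. This is a counterpart, for arbitrary ambient manifolds, of results due to Thorbergsson, Christ and Lytchak.
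\end{abstract}

\maketitle

\section{Introduction}

We first fix the terminology and then state our results, Theorems \ref{thm-main} and \ref{thm-dual} and Corollary \ref{cor-biquotient}.

A singular foliation $\F$ of a complete Riemannian manifold $M$ is \emph{Riemannian} if a geodesic that starts orthogonally to a leaf stays orthogonal to the leaves. Such geodesics are called \emph{horizontal}. The foliation is \emph{polar} if every regular point lies on a \emph{section}, that is, on a complete totally geodesic immersed submanifold that meets all leaves, always orthogonally, and whose dimension is the codimension $n$ of the regular leaves. The \emph{dual leaf} of a point is the set of points joined to it by broken horizontal geodesics \cite{Wi}. We call $\F$ \emph{horizontally connected} if there is only one dual leaf.

Suppose that $M$ is compact and simply connected and that the sections have constant curvature $1$ or $0$. We speak of the \emph{spherical case} and the \emph{flat case}. Then $M/\F$ is a chamber of a reflection group $W$ of $S^n\subset\R^{n+1}$ or of $\R^n$; see \cite{AT,Al11}. We call $\F$ \emph{irreducible} if $W$ acts irreducibly on $\R^{n+1}$, respectively is an irreducible affine Weyl group.

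The basic examples are the orbits of the following actions, which we call \emph{model actions} of a group $K$ on a manifold $N$.
\begin{itemize}
\item In the spherical case, $N$ is the unit sphere in the isotropy representation of an irreducible symmetric space.
\item In the flat case, $N$ is a compact simply connected Lie group $G$, on which the fixed groups of two involutions act from the left and from the right. This is a \emph{Hermann action}; see \cite{HPTT}.
\end{itemize}
In both cases $K$ is the compact connected group that acts effectively. Further examples are obtained by twisting. Let $K$ act on a connected manifold $E$ in such a way that the diagonal action on $E\times N$ is free. Then the sets $(E\times Ky)/K$, $y\in N$, are the leaves of a polar foliation of $(E\times N)/K$, with leaf space $N/K$. Its leaves are in general not homogeneous.

Our main result is that there are no other examples.

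\begin{theorem}\label{thm-main}
Let $\F$ be an irreducible polar foliation of codimension $n\geq3$ on a compact simply connected Riemannian manifold $M$. Assume that
\begin{enumerate}
\item[(a)] the sections have constant curvature $1$, or
\item[(b)] the sections are flat and $\F$ is horizontally connected.
\end{enumerate}
Then there are a model action of $K$ on $N$ and a compact connected $K$-manifold $E$ such that $K$ acts freely on $E\times N$ and $(M,\F)$ is foliated diffeomorphic to $(E\times N)/K$. The diffeomorphism induces an isometry of the leaf spaces. In case {\rm(a)} it also preserves the sections.
\end{theorem}

The known homogeneity theorems require a special ambient space. Irreducible polar foliations of codimension at least three in Euclidean space come from isotropy representations, by Thorbergsson \cite{Th} and Dadok \cite{Da}. Heintze and Liu \cite{HL} proved homogeneity in Hilbert space. Christ \cite{Ch} deduced it for flat sections in compact symmetric spaces (see also \cite{GH}), where the resulting actions were classified by Kollross \cite{Ko}. Spherical sections in symmetric spaces were treated by Lytchak \cite{Ly14} and, in codimension two, by Wiesendorf \cite{Wie}. On more general manifolds, Fang, Grove and Thorbergsson \cite{FGT} classified polar \emph{actions} in positive curvature. For polar foliations of arbitrary simply connected manifolds, Alexandrino and Gorodski \cite{AG} and Alexandrino \cite{Al11} showed that the leaves are level sets of a smooth map, as in the isoparametric case. Theorem \ref{thm-main} shows that, in its range, the foliation itself comes from a symmetric space.

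For horizontally connected foliations, the theorem determines the type of the manifold.

\begin{corollary}\label{cor-biquotient}
Let $\F$ be as in Theorem \ref{thm-main} and horizontally connected. Then there are a compact Lie group $C$, a homomorphism $K\to C$ and a closed subgroup $D\subset C$ such that $D\times K$ acts freely on $C\times N$ and
\[ M\cong D\backslash (C\times N)/K. \]
The leaves are the images of the orbits of the polar action of $C\times K$ on $C\times N$. In particular $M$ is a biquotient, and it has a metric of nonnegative sectional curvature for which $\F$ is polar.
\end{corollary}

In the flat case without horizontal connectedness we obtain less, namely a description of each dual leaf.

\begin{theorem}\label{thm-dual}
Let $\F$ be an irreducible polar foliation of codimension $n\geq 3$ with flat sections on a compact simply connected manifold $M$. There is a Hermann action of $K$ on $N$ with $N/K=M/\F$ such that every dual leaf is the image of a foliated immersion $(E\times N)/K\to M$, where $E$ is a homogeneous space of a connected Lie group and $K$ acts freely on $E\times N$.
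\end{theorem}

The bound $n\geq3$ is sharp in Theorem \ref{thm-main}(a). There a horizontally connected $M$ is a quotient of a sphere by a free action of a compact group, as the proof of Corollary \ref{cor-biquotient} shows. The Cayley plane is not such a quotient, but it carries irreducible polar foliations of codimension two \cite{PoT,Wie}, and these are horizontally connected by \cite{Wi}. We make no claim about flat sections in codimension two.

The proof builds a Lie algebra from the slices and lets a subalgebra of it act on a principal bundle over a regular leaf. Passing from residues of rank at most three to a global structure is the idea of Tits's local approach \cite{Ti}, used for polar foliations in \cite{Ly14,FGT}. Assembling a Lie bracket from slices goes back to Eschenburg and Heintze \cite{EH}, and rebuilding a polar manifold from a chamber to Grove and Ziller \cite{GZ}. In the flat case the algebra is an infinite dimensional loop algebra. We show that it acts on each orbit through a finite dimensional quotient, and then untwist this action into an action of a compact group.

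Section 2 collects what we need about slices. In Section 3 we construct the Lie algebra and its action. In Section 4 we find the model action and carry out the untwisting. The results above are proved in Section 5.

\section{Facts about polar foliations and their slices}

From now on $\F$ is an irreducible polar foliation of codimension $n\geq3$ on a compact simply connected manifold $M$, in the spherical or in the flat case. Horizontal connectedness is not assumed.

The leaf space $B=M/\F$ is a simplex in the unit sphere of $\fa=\R^{n+1}$, or in $\fa=\R^n$. Let $B_i$, $i\in I=\{1,\dots,n+1\}$, be its walls and $\nu_i\in\fa$ their inner unit normals. For $J\subsetneq I$ let $B_J=\bigcap_{i\in J}B_i$, with relative interior $B_J^\circ$, and let $\fa_J$ be the span of the $\nu_i$, $i\in J$. Let $\fa_J^+=\{a\in\fa_J:\langle a,\nu_i\rangle\geq0 \text{ for } i\in J\}$. We say that $J$ is \emph{connected} if it spans a connected part of the Coxeter diagram. Since $n\geq3$, any three walls meet.

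The next two facts are proved in \cite{Al04,AT,Ly10}; see also \cite[Section 2]{Al11} and, for the local triviality, \cite{MR}. Fix a regular leaf $L$.

\begin{enumerate}
\item[(F1)] Every $x\in L$ lies in a unique \emph{chamber} $C_x$, the closure of its component in the regular part of a section. It projects isometrically onto $B$. Let $\Phi(x,b)$ be the point of $C_x$ over $b$. Then $\Phi(\cdot,b)$ is a submersion of $L$ onto the leaf $L_b$, and $\Phi$ maps $L\times B^\circ$ diffeomorphically onto the regular set.
\item[(F2)] Let $b\in B_J^\circ$ and $y\in L_b$. The normal space of $L_b$ at $y$ is an orthogonal sum $T_bB_J\oplus\fp(y)$. The first summand is tangent to all chambers through $y$. The second carries an isoparametric foliation with Weyl group $W_J$, whose Weyl chambers correspond bijectively, by taking tangent cones, to the chambers through $y$. These foliations are locally trivial along $L_b$, with orthogonal trivializations.
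\end{enumerate}

Two chambers through $y$ therefore share their whole face over $B_J$. So the fiber $R_J(x)$ of $\Phi(\cdot,b)$ through $x$ does not depend on $b\in B_J^\circ$. We call it the \emph{$J$-residue} of $x$. Each $x'\in R_J(x)$ gives an isometric embedding $\iota_{x'}:\fa_J\to\fp(y)$, which sends $\nu_i$ to the inner normal of the $i$th wall of $C_{x'}$. The images of these embeddings cover $\fp(y)$. Chambers and their walls are totally geodesic, so the vectors $\iota_{x'}(\nu_i)$ are parallel along the common closed face. Hence parallel translation identifies the spaces $\fp(y)$, for $b\in B_J^\circ$, with one foliated Euclidean space $\fp_J(x)$. For $J'\subset J$ it also embeds $\fp_{J'}(x)$ in $\fp_J(x)$, as the slice at the face of type $J'$ of $\iota_x(\fa_J^+)$.

We record two consequences.

\begin{enumerate}
\item[(F3)] The group $\pi_1(L)$ is normally generated by those residues $R_i(x)$ that are circles. Indeed, these circles are the meridians of the strata of codimension two, the other singular strata have larger codimension, and $M$ is simply connected.
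\item[(F4)] The dual leaves are the sets $\Phi(L'\times B)$, where $L'\subset L$ is a class of the equivalence relation generated by the residues $R_i$, $i\in I$. Indeed, a horizontal geodesic segment lies in finitely many chambers of a section, and any two points of a residue are joined by a chain of residues of rank one.
\end{enumerate}

These facts apply to the orbits of a model action as well.

\begin{lemma}\label{lem-slices}
There are linear forms $\alpha_i=c_i\langle\nu_i,\cdot\rangle$ with $c_i>0$ and, for $x\in L$ and $J\subsetneq I$, real semisimple Lie algebras $\fg_J(x)=\fk_J(x)\oplus\fp_J(x)$ without compact ideals and with Cartan involution $\theta$, such that:
\begin{enumerate}
\item[(1)] the leaves in $\fp_J(x)$ are the orbits of the isotropy representation, $\iota_x(\fa_J)$ is maximal abelian, and the $\alpha_i$, $i\in J$, are the simple restricted roots;
\item[(2)] for $J'\subset J$, the algebra $\fg_{J'}(x)$ is the subalgebra of $\fg_J(x)$ generated by the root spaces of $\pm\alpha_i$, $i\in J'$;
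\item[(3)] $\fg_J(x)$ depends smoothly on $x$, and only on the residue $R_J(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $J$ is connected and $|J|\geq3$, the foliation of $\fp_J(x)$ is that of an irreducible isotropy representation \cite{Th,Da}. A connected $J$ with $|J|=2$ lies in a connected triple, which is a proper subset of $I$. Passing to a slice, we get the same conclusion for $J$.

In both cases the curvature tensor of the symmetric space is determined by the foliation up to a factor. To see this, let $K^+$ be the identity component of the group of linear isometries that preserve every leaf. It is irreducible and not transitive on the sphere. By Simons's theorem \cite{Si}, a nonzero curvature tensor with values in its Lie algebra is that of an irreducible symmetric space, and so has nonzero scalar curvature. Hence such tensors form a line.

So for every edge $\{i,j\}$ of the diagram the ratio of the lengths of the two simple roots is well defined. It is continuous in $x$ and has finitely many possible values, so it is constant. The diagram is a tree, or a cycle in which all these ratios equal $1$. We can therefore choose the $c_i$ with these ratios, and scale the brackets so that (1) holds for connected $J$ with $|J|\geq 2$.

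Define $\fg_i(x)\subset\fg_{ij}(x)$ by (2), where $j$ is a neighbor of $i$. Two neighbors of $i$ form a connected triple with $i$, so the choice of $j$ does not matter. For arbitrary $J$ take the direct sum over the components of $J$. An isoparametric foliation splits according to the components of its diagram \cite{PT}, so (1) and (2) follow.

Smoothness follows from (F2). For the rest of (3) we only need to consider a component $\{i\}$ of $J$ and a point $x'\in R_l(x)$ with $l\in J$. Let $j$ be a neighbor of $i$ and $J'$ the component of $\{i,j,l\}$ that contains $i$. Then $\fg_{J'}(x')=\fg_{J'}(x)$. The subalgebras $\fg_i(x')$ and $\fg_i(x)$ coincide if $l\notin J'$, and otherwise they differ by an element of $\exp\ad\fk_l(x)$. Since $l=i$ or $\nu_l\perp\nu_i$, such an element preserves $\fg_i(x)$.
\end{proof}

In the flat case we choose the origin of $\fa$ and a common factor of the $c_i$ so that
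\[ B=\{a\in\fa:\ 1+\alpha_i(a)\geq0\ \text{for all } i\in I\}. \]
We grade $\fg_J(x)$ by the height of restricted roots. Its part of degree one is the sum of the simple root spaces $\fu_i(x)$, $i\in J$. We give $\fu_i(x)$ the norm $|u-\theta u|$.

\section{Lie algebras and frames}

The aim of this section is the following theorem.

\begin{theorem}\label{thm-frames}
There is a graded real Lie algebra $\fg=\bigoplus_{k\in\Z}\fg^k$ with an involution $\theta$, $\theta\fg^k=\fg^{-k}$, and $(\pm1)$-eigenspaces $\fk$ and $\fp$, with the following properties.
\begin{enumerate}
\item[(1)] $\fg^0=\fm\oplus\fa$ with $\fm\subset\fk$ compact, and $\fg^1=\bigoplus_{i\in I}\fu_i$. For $J\subsetneq I$, the subalgebra $\fg_J=\fk_J\oplus\fp_J$ generated by $\fu_i$ and $\theta\fu_i$, $i\in J$, is isomorphic to $\fg_J(x)$.
\item[(2)] In the spherical case $\fg$ is simple, with Cartan involution $\theta$ and simple restricted roots $\alpha_i$. In the flat case $\fg$ is the loop algebra described in Lemma \ref{lem-loops}.
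\item[(3)] Let $H$ be the group of graded automorphisms of $(\fg,\theta)$ that fix $\fa$ pointwise. There is a compact principal $H$-bundle $\pi:P\to L$ whose points $e$ over $x$ induce isomorphisms $e_J:\fg_J\to\fg_J(x)$, equal to $\iota_x$ on $\fa_J$ and isometric on $\fp_J$.
\item[(4)] There is an $H$-equivariant homomorphism $X\mapsto X^*$ from $\fk$ to the vector fields on $P$, which extends the principal action of $\fm$. Write $e\cdot\exp X$ for the time one flow of $X^*$. If $X\in\fm+\fk_J$, then
\begin{equation}\label{eq-flow}
\pi(e\cdot\exp X)\in R_J(\pi e)\qquad\text{and}\qquad (e\cdot\exp X)_J=e_J\circ\exp(\ad X).
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{Motivation}

Suppose that $W$ has type $A_{n+1}$ and that all $R_i(x)$ are circles. A point of $P$ is then a choice of orientations of the $n+1$ circles through a point of $L$. When we move along the $i$th circle, we can carry the orientation of the $j$th circle with us inside the $\{i,j\}$-residue. This defines vector fields $X_i$ on $P$. The relations between $X_i$ and $X_j$ can be read off in the residues that contain $i$ and $j$, which are real flag manifolds. After scaling we find $[X_i,[X_i,X_j]]=-X_j$ for neighbors and $[X_i,X_j]=0$ otherwise. These relations define $\mathfrak{so}(n+2)$, which therefore acts on $P$. If the diagram is a cycle, the same relations define an infinite dimensional algebra.

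For higher multiplicities, orientations must be replaced by frames of the root spaces. We then have to check that a frame stays compatible with all residues of rank two when it is moved. This is where residues of rank three are needed.

\subsection{Construction of the Lie algebra}

Fix $x\in L$ and put $\fu_i=\fu_i(x)$ and $\fu=\bigoplus_{i\in I}\fu_i$. In $\fg_i(x)$ we have $[\fu_i,\theta\fu_i]=\fm_i\oplus\R\nu_i$, where $\fm_i$ is the centralizer of $\nu_i$ in $\fk_i(x)$. The algebra $\fm_i$ acts on every $\fu_j$ by the bracket of $\fg_{ij}(x)$, and it acts faithfully on $\fu_i$. We regard it as a subalgebra of $\mathfrak{so}(\fu)$ and put $\fm=\sum_i\fm_i$. We let $a\in\fa$ act on $\fu_i$ as $\alpha_i(a)$.

Computing in $\fg_{ijl}(x)$, we see that $\fm_i$ normalizes $\fm_j$ in $\mathfrak{so}(\fu)$, and that it acts on $\fg_{jl}(x)$ by derivations that commute with $\theta$. So $\fg^0=\fm\oplus\fa$ is a reductive subalgebra of $\mathfrak{gl}(\fu)$ that acts on all $\fg_{jl}(x)$ by derivations. Use the brackets of the $\fg_i(x)$, and put $[\fu_i,\theta\fu_j]=0$ for $i\neq j$. Then $\theta\fu\oplus\fg^0\oplus\fu$ is a local Lie algebra in the sense of Kac. By \cite[Proposition 4]{Ka68} it is the local part of a graded Lie algebra $\tilde\fg$ whose positive and negative parts are the free Lie algebras on $\fu$ and $\theta\fu$. This algebra is also graded by $\Z^I$, and $\theta$ extends to it.

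Let $\fr_{ij}$ be the kernel of the map from the free Lie algebra on $\fu_i+\fu_j$ to $\fg_{ij}(x)$. It lies in degrees $\geq2$ and is invariant under $\ad\fg^0$ and $\ad\theta\fu$. Hence the ideal $\fr$ that the $\fr_{ij}$ generate in the positive part is an ideal of $\tilde\fg$. We define
\[ \fg(x)=\tilde\fg/(\fr\oplus\theta\fr), \]
and write $\fg$ for it while $x$ is fixed. Let $\fn$ be its positive part.

By the $\Z^I$-grading, the positive part of $\fg_J$ is defined by the relations $\fr_{ij}$ with $i,j\in J$. So for $J\neq I$ there is a graded surjection
\begin{equation}\label{eq-surjection}
\fg_J\to\fg_J(x)
\end{equation}
that is the identity on the $\fu_i$. For $|J|\leq2$ its kernel has degree zero and is central. Since $\fg_J$ is perfect and $\fg_J(x)$ is semisimple, \eqref{eq-surjection} is an isomorphism in this case.

\subsection{The type of the Lie algebra}

Let $\kappa$ be the composition of $\theta$ with complex conjugation on $\fg_\C$. Its fixed algebra is $\fk\oplus\sqrt{-1}\,\fp$.

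\begin{lemma}\label{lem-type}
If $J\neq I$, or in the spherical case, $\fg_J$ is semisimple with Cartan involution $\theta$, and \eqref{eq-surjection} is an isomorphism for $J\neq I$. In the flat case $\fg_\C$ is a direct sum of algebras $\fg'(A)/\mathrm{center}$, where $\fg'(A)$ is the derived Kac--Moody algebra of an indecomposable matrix $A$ of affine type, and $\kappa$ is the compact involution of each summand.
\end{lemma}

\begin{proof}
Choose a maximal abelian subalgebra $\ft\subset\fm$ and positive roots of $\fm_\C$. Call the simple roots of $\fm_\C$ \emph{black nodes}. Call the lowest weights of $(\ft\oplus\fa)_\C$ on the irreducible summands of $(\fu_i)_\C$ \emph{white nodes over $i$}. Let $e_\beta$ be a weight vector for the node $\beta$.

For $i\neq j$, the algebra $\fg^0+\fg_{ij}$ is reductive, with Cartan subalgebra $\ft\oplus\fa$. Its elements of nonnegative degree form a parabolic subalgebra whose nilradical is generated in degree one. Hence the simple roots of its complexification are exactly the black nodes and the white nodes over $i$ and $j$. Moreover $\kappa$ is a compact conjugation of its semisimple part. So we can scale $e_\beta$ such that $f_\beta=-\kappa e_\beta$ and $h_\beta=[e_\beta,f_\beta]$ satisfy $\beta(h_\beta)=2$. Any two nodes belong to one of these reductive algebras. Therefore $A=(\gamma(h_\beta))_{\beta,\gamma}$ is a generalized Cartan matrix, and the $e_\beta,f_\beta,h_\beta$ satisfy its Chevalley--Serre relations. They generate $\fg_\C$, because $\fg^0=[\fu,\theta\fu]$.

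Let $A_J$ be the submatrix given by the black nodes and the white nodes over $J$. Consider $v=\sum_{i\in J}v_i\alpha_i$ with all $v_i>0$, extended by zero on $\ft$. As $\fm$ acts with trace zero, $(\dim\fu_i)\alpha_i$ is the sum of the weights of $(\fu_i)_\C$. Hence $v=\sum n_\beta\beta$ with $n_\beta\geq0$, and $n_\beta>0$ for the white nodes over $J$. The entries of the vector $A_J(n_\beta)$ are the numbers $v(h_\beta)$. Such a number is zero if $\beta$ is black, and it is a positive multiple of $\langle v,\alpha_j\rangle$ if $\beta$ is white over $j$.

We use the following part of Vinberg's classification \cite[Theorem 4.3]{Ka}. If an indecomposable generalized Cartan matrix $A'$ has a vector $w\neq0$ with $w\geq0$ and $A'w\geq0$, then $A'$ is of finite type when $A'w\neq0$, and of affine type when $A'w=0$.

If $W_J$ is finite, we can choose $v$ with $\langle v,\alpha_j\rangle>0$ for all $j\in J$. Then every component of $A_J$ with a white node is of finite type, and so are the others, which belong to $\fm$. By Serre's theorem $([\fm,\fm]+\fg_J)_\C$ is semisimple, with compact conjugation $\kappa$. So its ideal $(\fg_J)_\C$ is semisimple. The kernel of \eqref{eq-surjection} is a graded ideal that is zero in degrees $\pm1$. The complementary ideal then contains the generators, so the kernel is zero.

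In the flat case, for $J=I$, we can choose $v=0$ because $B$ is a simplex. Every component of $A$ contains a white node, since $\fm$ acts faithfully on $\fu$. So all components are affine. By the theorem of Gabber and Kac \cite[Theorem 9.11]{Ka} we get a surjection $\fg'(A)\to\fg_\C$. It is graded if we give white nodes degree $1$ and black nodes degree $0$. It kills the center, since $\fg^0$ acts faithfully on $\fu$. Modulo its center, the algebra of each component has no nontrivial graded ideal \cite[Theorem 8.5, Lemma 8.6]{Ka}, and no $e_\beta$ is zero in $\fg_\C$. So the kernel is the center.
\end{proof}

The algebra $\fg$ is not a direct sum of two nonzero graded $\theta$-invariant ideals. Indeed, the weight spaces $\fu_i$ would split accordingly. Each of the simple algebras $\fg_{ij}$, for an edge $\{i,j\}$, would lie in one summand, and the diagram is connected. In the spherical case $\fg$ is therefore simple. In the flat case $\fg_\C$ has one summand, or two summands exchanged by $\theta$.

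\begin{lemma}\label{lem-loops}
In the flat case there are a compact semisimple Lie algebra $\fc$, an integer $m\geq1$ and, with $\ell=\pi/m$, involutions $\rho_0,\rho_\ell$ of $\fc$ with $(\rho_\ell\rho_0)^m=1$, such that the following holds. The algebra $\fg_\C$ consists of the $2\pi$-periodic trigonometric polynomials $u:\R\to\fc_\C$ with $u(t+2\ell)=\rho_\ell\rho_0u(t)$. Degree $k$ corresponds to frequency $k$. The spaces $\fk$ and $\sqrt{-1}\,\fp$ consist of the $\fc$-valued ones with
\begin{equation}\label{eq-symmetry}
u(-t)=\pm\rho_0u(t),\qquad u(2\ell-t)=\pm\rho_\ell u(t),
\end{equation}
with the signs $+$ and $-$ respectively.
\end{lemma}

\begin{proof}
Let $\cL$ be a summand of $\fg_\C$. By \cite[Theorems 8.3 and 8.5]{Ka}, it is the algebra of trigonometric polynomials with values in a simple algebra $\fc_\C$ and with $u(t+2\ell)=\sigma u(t)$, where $\sigma^m=1$. Degree is frequency, and the compact form consists of the $\fc$-valued loops; see also \cite{HG}.

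Suppose that $\fg_\C=\cL$. By \cite[Lemma 8.6]{Ka}, the maximal ideals of $\cL$ are the kernels of the evaluations at points of $\C$. So $(\theta u)(0)=\rho_0u(t_0)$ for some $t_0$ and some automorphism $\rho_0$. As $\theta$ commutes with $\kappa$, the number $t_0$ is real and $\rho_0$ preserves $\fc$. As $\theta$ reverses degrees, $(\theta u)(t)=\rho_0u(t_0-t)$. After a shift of the parameter, $(\theta u)(t)=\rho_0u(-t)$.

If $\fg_\C=\cL\oplus\theta\cL$, we represent $\theta u$ by $t\mapsto u(-t)$ for $u\in\cL$. We get the same formula for $\theta$, with $\fc\oplus\fc$, $(\sigma,\sigma^{-1})$ and the exchange of the factors in place of $\fc$, $\sigma$ and $\rho_0$.

In both cases $\rho_0^2=1$ and $\rho_0\sigma\rho_0=\sigma^{-1}$. Put $\rho_\ell=\sigma\rho_0$.
\end{proof}

\subsection{Frames}

Put $\fg=\fg(x_0)$ for a fixed $x_0\in L$. A \emph{frame} at $x$ is a graded isomorphism $e:\fg\to\fg(x)$ that commutes with $\theta$ and is the identity on $\fa$. Its restrictions $e_J$ are isometric on $\fp_J$, because an invariant inner product on $\fp_J$ is determined by its restriction to $\fa_J$.

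By the construction of $\fg(x)$, a frame is the same as a family of isometries $\fu_i\to\fu_i(x)$ such that each pair of them extends to an isomorphism $\fg_{ij}\to\fg_{ij}(x)$ commuting with $\theta$. An element of degree at least $2$ in $\fg_{ij}(x)$ is zero if it commutes with all elements of degree $-1$. So this condition says that the isometries preserve the triple product $[[u,\theta v],w]$ on $\fu$.

The triple product depends smoothly on $x$. It falls into only countably many orbits of the compact group $\prod_iO(\fu_i)$. In the spherical case this is because there are countably many simple real Lie algebras. In the flat case it follows from Lemma \ref{lem-loops}, since a finite dihedral group has finitely many conjugacy classes of homomorphisms to $\mathrm{Aut}(\fc)$. Invariant polynomials separate the orbits and $L$ is connected, so only one orbit occurs. Hence the frames form a smooth principal bundle $\pi:P\to L$ with compact structure group $H$. This proves (1)--(3) of Theorem \ref{thm-frames}.

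\subsection{Proof of Theorem \ref{thm-frames}(4)}

For $J\subsetneq I$ let $P^J$ be the bundle over $L$ of graded isomorphisms $\varphi:\fg_J\to\fg_J(x)$ that commute with $\theta$ and equal $\iota_x$ on $\fa_J$. The connected group of automorphisms of $\fg_J$ generated by $\ad(\fm+\fk_J)$ acts on $P^J$ from the right. An element $k$ sends $(x,\varphi)$ to $(x',\varphi\circ k)$, where $x'\in R_J(x)$ is the point with $\iota_{x'}=\varphi\circ k|_{\fa_J}$. This makes sense by Lemma \ref{lem-slices}(3).

Let $X\in\fm+\fk_i$ and $e\in P$. The elements $e_J\circ\exp(\ad X)$, for $J\ni i$, lie over one point $x'\in R_i(\pi e)$, and they are compatible with inclusions. They define isometries $\fu_j\to\fu_j(x')$ for all $j$. For any $j$ and $l$, these isometries extend to $\fg_{jl}$, because we may take $J=\{i,j,l\}$. So they form a frame, which we call $e\cdot\exp X$. This defines an $H$-equivariant smooth action of $\fm+\fk_i$ on $P$. For $J\ni i$, the map $P\to P^J$ is equivariant for it.

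For fixed $i$ and $j$, the bundle $P$ embeds in $\prod_lP^{\{i,j,l\}}$, on which $\fm+\fk_{ij}$ acts. Hence our vector fields satisfy all relations that hold in $\fm+\fk_{ij}$. The next lemma shows that they extend to a homomorphism on $\fk$. Then \eqref{eq-flow} follows, because $P\to P^J$ is equivariant for generators of $\fm+\fk_J$. In the split case the lemma is due to Berman \cite{Be}.

\begin{lemma}
The algebra $\fk$ is generated by $\fm$ and the elements $u+\theta u$, $u\in\fu$. The relations that hold in the subalgebras $\fm+\fk_{ij}$ are defining relations.
\end{lemma}

\begin{proof}
Filter $\fk=\fm\oplus\{y+\theta y:y\in\fn\}$ by the degree of $y$. Then $\gr\fk=\fm\ltimes\fn$. Since $\fu$ generates $\fn$, we get the first statement. Moreover, on $\fk$ and on each $\fm+\fk_{ij}$, this is the filtration by the number of generators $u+\theta u$ in a bracket.

Let $\tilde\fk$ be the algebra with the stated presentation, filtered by this number. A relation of degree $k$ in $\fr_{ij}$, evaluated on the elements $u+\theta u$, has filtration less than $k$ in $\fm+\fk_{ij}$, and hence in $\tilde\fk$. So there is a surjection $\fm\ltimes\fn\to\gr\tilde\fk$. Its composition with $\gr\tilde\fk\to\gr\fk$ is the identity. Thus $\tilde\fk\to\fk$ is an isomorphism.
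\end{proof}

This completes the proof of Theorem \ref{thm-frames}. \qed

\medskip

For $X\in\fm+\fk_i$, the derivation $\ad X$ of $\fg$ is locally finite, since it preserves the subalgebras $\fg_{ij}$, which generate $\fg$. We call $X$ a \emph{turn} if $\exp(\ad X)$ fixes $\nu_i$. In that case $\exp(\ad X)\in H$ and $e\cdot\exp X=e\circ\exp(\ad X)$. All elements of $\fm$ are turns.

\section{Model actions and loop algebras}

We now pass from $\fk$ to a compact Lie algebra. In the flat case we write $\hat v=\sqrt{-1}\,v$ for $v\in\fp$. The constant loops in $\sqrt{-1}\,\fp$ are the $\hat a$, $a\in\fa$, and they satisfy $\rho_0\hat a=\rho_\ell\hat a=-\hat a$.

The algebra $\fk$ is then a finitely generated module over $\mathcal R=\R[\cos mt]$, and its bracket is $\mathcal R$-bilinear. For $0\neq f\in\mathcal R$ let $Z\subset\C$ be the zero set of $f$. Let $\fk_Z$ be the algebra of germs along $Z$ of holomorphic maps to $\fc_\C$ that satisfy \eqref{eq-symmetry} with the sign $+$, and $u(\bar t)=\overline{u(t)}$. Then
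\begin{equation}\label{eq-interpolation}
\fk/f\fk=\fk_Z/f\fk_Z .
\end{equation}
Indeed, $Z/2\pi\Z$ is finite, so trigonometric polynomials realize all $2\pi$-periodic jets along $Z$. The symmetry conditions are achieved by averaging over a finite group. Finally, a trigonometric polynomial whose germ is divisible by $f$ is divisible by $f$.

\begin{lemma}\label{lem-model}
There are a model action of a group $K$, with Lie algebra $\bar\fk$, on a manifold $N$, an isometric identification of $B$ with a chamber of $N$, and a surjective homomorphism $\ep:\fk\to\bar\fk$, with the following properties. For $b\in B_J^\circ$, the map $\ep$ sends $\fm+\fk_J$ isomorphically onto the isotropy algebra of $b$. The slice representation at $b$ is $T_bB_J\oplus\fp_J$.
\end{lemma}

\begin{proof}
In the spherical case let $N$ be the unit sphere of $\fp$ and $\ep$ the identity.

In the flat case let $G$ be the simply connected group with Lie algebra $\fc$. Let $G^{\rho_0}\times G^{\rho_\ell}$ act on $N=G$ by $(k_0,k_\ell)g=k_0gk_\ell^{-1}$, and put $\ep(u)=(u(0),u(\ell))$. This map is surjective by \eqref{eq-interpolation}. Send $b\in B$ to $g=\exp(\ell\hat b)$. The isotropy algebra of $g$ and the right translated normal space of its orbit are
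\[ \fc^{\rho_0}\cap\Ad(g)\fc^{\rho_\ell}\qquad\text{and}\qquad \fc^{-\rho_0}\cap\Ad(g)\fc^{-\rho_\ell}. \]
Associate to an element $Y$ of one of these spaces the curve
\begin{equation}\label{eq-isotropy}
u(t)=\Ad(\exp(-t\hat b))Y .
\end{equation}
It satisfies \eqref{eq-symmetry}. So the two spaces are identified with the solutions of $u'=-[\hat b,u]$ in $\fk$ and in $\sqrt{-1}\,\fp$.

An element of $\Z^I$-degree $(k_i)$ solves this equation if and only if $\sum_ik_i(1+\alpha_i(b))=0$. The $k_i$ all have the same sign, so this means that $k_i=0$ for $i\notin J$. The two spaces are therefore $\fm+\fk_J$ and $\sqrt{-1}(\fa+\fp_J)$. In particular $B^\circ$ is mapped to regular points and $\partial B$ to singular points, so $B$ is mapped onto a chamber.

It remains to compare the metrics. The Killing form, of $\fg$ in the spherical case and of $\fc$ in the flat case, gives an inner product on $\fa$ and invariant inner products on the $\fp_J$. For an edge $\{i,j\}$ the representation $\fp_{ij}$ is irreducible, so there the inner product is a multiple of the given one. The factor is the same for all edges because the diagram is connected. For non-adjacent $i$ and $j$, the vectors $\nu_i\in[\fk_i,\fp_i]$ and $\nu_j$ are orthogonal for both inner products. So after scaling all identifications are isometric.
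\end{proof}

In the spherical case let $E$ be a connected component of $P$. In the flat case let $E$ be an orbit of the group generated by the flows of the $X^*$, $X\in\fm+\fk_i$, $i\in I$. These flows preserve the algebra $\fk^*$. By Sussmann's theorem \cite{Su}, $E$ is then an immersed submanifold with $T_eE=\fk^*(e)$. Let $\fh$ be the Lie algebra of $H$.

\begin{proposition}\label{prop-untwist}
There are a simply connected Lie group $Q$ acting on $E$ from the right, transitively in the flat case, homomorphisms $q:\fk\to\fq$ and $j:\bar\fk\to\fq$ to its Lie algebra, and a smooth map $c:B\to Q$, such that:
\begin{enumerate}
\item[(1)] the action field of $q(X)$ is $X^*|_E$;
\item[(2)] $j\ep(X)=\Ad(c(p))\,q(X)$ for $X\in\fm+\fk_J$ and $p\in B_J$;
\item[(3)] if $X$ is a turn, then $\exp q(X)$ commutes with every $c(p)$;
\item[(4)] if $\eta\in\fh$ and $\eta^*$ is tangent to $E$ at one point, then $\eta\in\fm$.
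\end{enumerate}
\end{proposition}

\begin{proof}
In the spherical case take $\fq=\fk$, $q=j=\mathrm{id}$ and $c\equiv1$. Here $\fh=\fm$, because all derivations of $\fg$ are inner. Now consider the flat case.

\emph{Step 1: the action on $E$ is finite dimensional.} Fix $e\in E$. The subalgebra $\fs=\{X\in\fk:X^*(e)=0\}$ has finite codimension. Given $u,v\in\fk$, the spaces $U=\{r\in\mathcal R:ru\in\fs\}$ and $V=\{r\in\mathcal R:rv\in\fs\}$ have finite codimension in $\mathcal R$, and $UV[u,v]\subset\fs$.

The span of $UV$ contains a nonzero ideal of $\mathcal R$. To see this, note that this span has finite codimension. Let $\lambda$ be a linear form that vanishes on it. The bilinear form $\lambda(rr')$ vanishes on $U\times V$, so it has finite rank. Its radical is a nonzero ideal contained in $\ker\lambda$. Now intersect these ideals over a basis of the forms $\lambda$.

The module $[\fk,\fk]$ is generated by finitely many brackets, so $f_1[\fk,\fk]\subset\fs$ for some $f_1\neq0$. By \eqref{eq-interpolation}, the fiber of $\fk$ at a point of $(0,\ell)$ is the perfect algebra $\fc$. Hence $\fk/[\fk,\fk]$ is a torsion module, and $f\fk\subset\fs$ for some $f\neq0$. The ideal $f\fk$ is invariant under $\exp(\ad X)$ for $X\in\fm+\fk_i$. So it acts trivially on all of $E$.

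Let $q:\fk\to\fq=\fk/f\fk$ be the projection. The fields $X^*$ are complete, since $P$ is compact. So the simply connected group $Q$ of $\fq$ acts transitively on $E$, and (1) holds.

\emph{Step 2: untwisting.} We use \eqref{eq-interpolation}. An element of $\fk_Z$ is determined by its germs at the points of $Z$ in the strip $0\leq\mathrm{Re}\,t\leq\ell$. Apart from reality, the only conditions on these germs are the first equation of \eqref{eq-symmetry} on the line $\mathrm{Re}\,t=0$ and the second on the line $\mathrm{Re}\,t=\ell$. At a point of $Z$ in the strip, put $\tau=\ell$ if its real part is $\ell$, and $\tau=0$ otherwise. For $(Y_0,Y_\ell)\in\bar\fk$ and $p\in\fa$ define elements of $\fk_Z$ by the germs
\[ j(Y_0,Y_\ell)(t)=Y_\tau,\qquad \eta_p(t)=(t-\tau)\,\hat p . \]
They satisfy the conditions above. We regard them as elements of $\fq$ and put $c(p)=\exp\eta_p$.

The map $j$ is a homomorphism. Let $X\in\fm+\fk_J$ and $p\in B_J$. By \eqref{eq-isotropy} we have $X(t)=\Ad(\exp(-t\hat p))X(0)$. Therefore
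\[ \Ad(\exp\eta_p(t))X(t)=\Ad(\exp(-\tau\hat p))X(0)=X(\tau), \]
which is (2). If $X$ is a turn, then $\Ad(\exp X(t))\hat p=\hat p$ for all $p\in\fa$ and all real $t$, and hence for all complex $t$. So $\Ad(\exp q(X))$ fixes $\eta_p$, which gives (3).

\emph{Step 3: proof of (4).} The flows that define $E$ change $\eta^*$ only by elements of $\fk^*$, since $\eta$ acts on $\fk$ as a derivation. So $\eta^*$ is tangent to $E$ everywhere. Hence $\eta$ preserves the ideal $\mathfrak i=\{X\in\fk:X^*|_E=0\}$. This ideal is nonzero by Step 1, and it is proper by \eqref{eq-flow}.

The algebra $\fm$ is an ideal of the compact algebra $\fh$. After subtracting an element of $\fm$, we may assume that $\eta$ commutes with $\fm$. Then $\eta$ multiplies each $e_\beta$ by a scalar and $f_\beta$ by the opposite scalar. On a summand $\cL$ of $\fg_\C$, such a derivation is the sum of an element of $\ad(\ft\oplus\fa)_\C$ and a multiple of the degree derivation $d$. The derivation $d$ is not inner, and $\theta d\theta=-d$.

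If $\fg_\C=\cL$, the coefficient of $d$ is zero, because $\eta$ commutes with $\theta$. If $\fg_\C=\cL\oplus\theta\cL$, the projection identifies $\fk_\C$ with $\cL$. If the coefficient of $d$ on $\cL$ were not zero, $\mathfrak i_\C$ would be a nontrivial graded ideal of $\cL$, which is impossible. By symmetry the coefficient on $\theta\cL$ is zero too. So $\eta$ is inner and of degree zero. As it is real and commutes with $\theta$, it lies in $\fm$.
\end{proof}

\section{Proofs of the main results}

We keep the notation of Section 4. Let $\wK$ be the simply connected group with Lie algebra $\bar\fk$. It acts on $N$, and it acts on $E$ from the right through the homomorphism $j:\wK\to Q$. On $E\times N$ it acts by $k(e,y)=(e\,j(k)^{-1},ky)$.

\begin{proposition}\label{prop-map}
This action induces a free action of $K$ on $E\times N$. There is an immersion $(E\times N)/K\to M$ that maps $(E\times Kb)/K$ onto $\Phi(\pi(E),b)$ for every $b\in B$. If $\pi(E)=L$, this immersion is a diffeomorphism.
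\end{proposition}

\begin{proof}
\emph{Step 1: the principal isotropy group.} Let $\wK_B$ be the pointwise stabilizer of $B\subset N$. It is the isotropy group of every interior point of $B$. We claim that it is generated by the elements $\exp\ep(X)$, where $X$ is a turn.

These are exactly the elements of $\wK_B$ that are exponentials of isotropy algebras of points in the open walls. So they generate a normal subgroup of $\wK_B$, and this subgroup contains the identity component. By (F3), applied to $N$, the group $\pi_0(\wK_B)=\pi_1(\wK/\wK_B)$ is normally generated by the circle residues, and these are represented by turns. This proves the claim.

For a turn $X$, parts (2) and (3) of Proposition \ref{prop-untwist} give $j(\exp\ep(X))=\exp q(X)$. So for every $h\in\wK_B$ there is $h'\in H$ such that
\begin{equation}\label{eq-principal}
j(h)\,c(p)=c(p)\,j(h),\qquad e\,j(h)=e\circ h',\qquad \Ad(h)\circ\ep=\ep\circ h'
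\end{equation}
for all $p\in B$ and $e\in E$.

Since $h$ fixes $B$ and $N=\wK B$, it acts trivially on $N$ if and only if $\Ad(h)=1$. This holds if and only if $h'=1$, because $\ep$ is surjective and is injective on each $\fk_i$. So the action of $\wK$ on $E$ factors through $K$. Moreover the principal isotropy group $K_B\subset K$ acts freely on $E$, as the subgroup $H_1\subset H$ generated by the automorphisms $\exp(\ad X)$ of all turns $X$. This subgroup is normal in $H$.

\emph{Step 2: the map.} Let $\Gamma_J\subset\wK$ be the connected subgroup with Lie algebra $\ep(\fm+\fk_J)$. It acts on $\fp_J$, transitively on the Weyl chambers. So the isotropy group of $b\in B_J^\circ$ is $\wK_b=\Gamma_J\wK_B$. For $g\in\Gamma_J$ and $p\in B_J$, Proposition \ref{prop-untwist}(2) and \eqref{eq-flow} give
\begin{equation}\label{eq-key}
\pi\big(e\,j(g)\,c(p)\big)\in R_J\big(\pi(e\,c(p))\big),\qquad \big(e\,j(g)\,c(p)\big)_J=\big(e\,c(p)\big)_J\circ g \quad\text{on }\fp_J .
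\end{equation}

Choose a smooth $K$-invariant partition of unity $(\chi_i)_{i\in I}$ on $N$ such that $\chi_i$ vanishes near $KB_i$. Let $p_i$ be the vertex of $B$ opposite to $B_i$. In the flat case put $\gamma=\sum_i\chi_ip_i$, and in the spherical case normalize this sum. Then $\gamma:N\to B$ is smooth and invariant, and it maps a neighborhood of each face $B_J$ into $B_J$. It plays the role of the map that smooths the projection to the chamber in \cite{Al11}. Define $\Psi:E\times N\to M$ by
\[ \Psi(e,kb)=\Phi\big(\pi\big(e\,j(k)\,c(\gamma(b))\big),\,b\big),\qquad k\in\wK,\ b\in B. \]
By \eqref{eq-principal} and \eqref{eq-key}, the right side does not change if $k$ is multiplied on the right by an element of $\wK_b$. So $\Psi$ is well defined. It is $K$-invariant and maps $E\times Kb$ onto $\Phi(\pi(E),b)$.

The action of $K$ on $E\times N$ is free. Indeed, suppose that $k=gh\in\Gamma_J\wK_B$ fixes $(e,b)$, and put $p=\gamma(b)$. By \eqref{eq-principal}, the frames $e\,j(g)c(p)$ and $e\,c(p)$ lie over the same point of $L$. By \eqref{eq-key}, $g$ fixes $\fa_J$ pointwise. So $k\in\wK_B$, and by Step 1 its image in $K$ is trivial.

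\emph{Step 3: smoothness.} Let $b\in B_J^\circ$. Consider a point $z=\exp_b(a+v)$ of a small slice in $N$, with $a\in T_bB_J$ and $v\in\fp_J$. Then $\gamma(z)\in B_J$. We claim that
\begin{equation}\label{eq-slice}
\Psi(e,z)=\exp_{y}\big(a+e'_J(v)\big),\qquad\text{where } e'=e\,c(\gamma(z)),\quad y=\Phi(\pi e',b).
\end{equation}
If $v\in\fa_J^+$, this holds because the chamber $C_{\pi e'}$ is totally geodesic and isometric to $B$. In general $v=gv_0$ with $g\in\Gamma_J$ and $v_0\in\fa_J^+$. Then $\Psi(e,z)=\Psi(e\,j(g),\exp_b(a+v_0))$, and the claim follows from \eqref{eq-key}.

The map $(e,z)\mapsto(e',z)$ is a diffeomorphism. So \eqref{eq-slice} shows that $\Psi$ is smooth on the product of $E$ and the slice. By invariance it is smooth on $E\times N$.

In the variables $(e',a,v)$, the differential of \eqref{eq-slice} at $a=v=0$ maps the slice isomorphically onto the normal space of $L_b$, and $T_{e'}E$ into the tangent space of $L_b$. Its kernel therefore consists of the vectors in $T_{e'}E$ whose projection is tangent to $R_J(\pi e')$. These vectors lie in $(\fh+\fk_J)^*(e')$. By Proposition \ref{prop-untwist}(4) they lie in $(\fm+\fk_J)^*(e')$. So the kernel has dimension at most $\dim K_b$. Locally $(E\times N)/K$ is the quotient of the product of $E$ and the slice by the free action of $K_b$. Hence $\Psi$ induces an immersion $\bar\Psi:(E\times N)/K\to M$.

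\emph{Step 4: bijectivity.} Suppose that $\pi(E)=L$. Then $\bar\Psi$ is a surjective immersion, and hence a local diffeomorphism. By Proposition \ref{prop-untwist}(4), the same is true of the map $E/H_1\to L$.

The group $H$ permutes the components of $P$, and it permutes the orbits of the flows. So the stabilizer $H_E$ of $E$ in $H$ is simply transitive on the fibers of $E\to L$. Hence $E/H_1\to L$ is a connected regular covering with group $H_E/H_1$. A circle $R_i(x)$ is the projection of a curve $t\mapsto e\cdot\exp(tX)$, $0\leq t\leq1$, where $X\in\fk_i$ is a turn. So it lifts to a closed curve in $E/H_1$. By (F3) the covering is trivial. Thus the fibers of $E\to L$ are the orbits of $K_B$.

Now let $\Psi(e_1,b_1)=\Psi(e_2,b_2)$ with $b_1,b_2\in B$. Then $b_1=b_2=b$, say with $b\in B_J^\circ$. With $p=\gamma(b)$, the points $\pi(e_1c(p))$ and $\pi(e_2c(p))$ lie in the same $J$-residue. By \eqref{eq-key} we can move $e_1$ by an element of $\Gamma_J$ so that these points coincide. By the previous paragraph and \eqref{eq-principal}, $e_1$ and $e_2$ then differ by an element of $K_B$. So $\bar\Psi$ is injective.
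\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-main} and \ref{thm-dual}]
In the spherical case $E$ is a component of $P$, so $\pi(E)=L$. In the flat case \eqref{eq-flow} shows that $\pi(E)$ is a class of the equivalence relation in (F4), and every class arises in this way. So Proposition \ref{prop-map} gives Theorem \ref{thm-dual}. If $\F$ is horizontally connected, then again $\pi(E)=L$.

In both cases of Theorem \ref{thm-main}, the map $\bar\Psi$ is therefore a foliated diffeomorphism that induces the identity on $B$. The manifold $E$ is compact because $M$ and $K$ are. In the spherical case $c\equiv1$, so $\Psi$ maps each set $\{e\}\times kB$ onto a chamber. Hence $\bar\Psi$ preserves the sections.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-biquotient}]
It is enough to find a compact group $C$ and a homomorphism $K\to C$ such that the action of $K$ on $E$ extends to a transitive action of $C$. Then $E=D\backslash C$, and Theorem \ref{thm-main} gives $M\cong D\backslash(C\times N)/K$.

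In the spherical case each $K$-orbit in $E$ projects onto $L$, by (F4) and \eqref{eq-flow}. The fibers of $E\to L$ are orbits of $K_B$. So $K$ is transitive on $E$, and we take $C=K$. In particular $M$ is the quotient of the sphere $N$ by a free action of $D$.

In the flat case let $\bar Q$ be the quotient of $Q$ that acts effectively on $E$. We have a homomorphism $K\to\bar Q$. The map $E\times N\to M$ is a principal $K$-bundle, and $M$ and $N$ are simply connected. So the orbit map induces a surjection $\pi_1(K)\to\pi_1(E)$. Therefore $\pi_1(\bar Q)\to\pi_1(E)$ is surjective, and the isotropy groups of $\bar Q$ on $E$ are connected. By Montgomery's theorem \cite{Mo}, a connected Lie group that acts transitively on a compact manifold with connected isotropy groups has a transitive compact subgroup. Hence every maximal compact subgroup of $\bar Q$ is transitive. Let $C$ be one that contains the image of $K$.

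Finally, give $C$ a bi-invariant metric. Then $C\times N$ has nonnegative curvature, and by O'Neill's formula so has its quotient $M$. The sections of $N$ are horizontal for $C\times N\to M$, and they project to sections of $\F$.
\end{proof}

\end{document}
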